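# The Oxbury–Pauly quartic is a moduli space of triality bundles, and is self-dual

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $C$ be a smooth non-hyperelliptic complex curve of genus 4, with Jacobian $J$. Let $M=\mathcal{SU}_C(2)$ be the nine-dimensional moduli space of semistable rank 2 bundles with trivial determinant. Write $L_M$ for its determinant bundle and $V=H^0(M,L_M)$. The theta map embeds $M$ in $|2\Theta|=\mathbb P^{15}$ [BV, vGI].

**Previous results.** Narasimhan and Ramanan showed that $\mathcal{SU}(2)$ is $\mathbb P^3$ in genus 2, and is the Coble quartic for non-hyperelliptic curves of genus 3 [NR]. Pauly proved that the Coble quartic is self-dual [P].

For $C$ of genus 4 without vanishing theta-null, Oxbury and Pauly [OP] found a unique Heisenberg-invariant quartic $Q_C\subset\mathbb P^{15}$ singular along $M$. They conjectured that $M=\operatorname{Sing}Q_C$. Oxbury and Ramanan [OR] attached to a $g^1_3$ on $C$ a 14-dimensional moduli space $N\supset M$ of Galois $\mathrm{Spin}(8)$-bundles, and predicted that $N=Q_C$. To my knowledge both problems have remained open, even for general $C$.

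For general curves, projective normality is due to Abe [Ab], and Manon [Ma] bounded the degrees of the relations by 4. For curves with a vanishing theta-null, a Coble-type quartic section of a quadric was suggested in [GSW].

**New results.** We prove both conjectures, for every curve. Singular loci carry the scheme structure given by the Jacobian ideal.

**Theorem A.** *Fix any $g^1_3$ on $C$, cyclic or not. The theta map extends to a finite morphism $\varphi:N\to\mathbb P^{15}$.*

1. *If $C$ has no vanishing theta-null, then $\varphi$ is an isomorphism onto $Q_C$, and $M=\operatorname{Sing}Q_C$ as schemes.*
2. *Otherwise $\varphi$ is a double cover of a smooth quadric, branched along a quartic section whose singular scheme is $M$.*

In the next two theorems $C$ has no vanishing theta-null.

**Theorem B.** *The quartic $Q_C$ is projectively self-dual. Its dual is the corresponding quartic singular along $\mathcal{SU}_C(2,\omega_C)\subset(\mathbb P^{15})^\vee$.*

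**Theorem C.** *$M$ is projectively normal. Its ideal $I\subset S=\operatorname{Sym}V$ is minimally generated by the 16 partial derivatives of $Q_C$ and the 9 derivatives of $Q_C$ with respect to the moduli of $C$. The cubics alone generate $I_d$ for $d\ge5$. The minimal resolution is*
$$0\to S(-12)\to S(-9)^{16}\oplus S(-8)^9\to S(-7)^{144}\to S(-6)^{240}\to S(-5)^{144}\to S(-4)^9\oplus S(-3)^{16}\to I\to0.$$

Thus generation by cubics, as proposed in [OP], holds for the ideal sheaf and fails for the homogeneous ideal in exactly one degree.

We first determine all the singularities of $N$, using Luna slices as Laszlo did for $M$ [La]. We then show that $N$ is a Fano variety of index 12, and that Heisenberg symmetry forces its degree to be 4. Self-duality comes from $\mathrm{Spin}(8)\times\mathrm{Spin}(8)\to E_8$ and a stratum of codimension 14 among $E_8$-bundles on $\mathbb P^1$. The use of the $E_8$ theta divisor as a pairing follows the idea of [BP].

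We use the following known facts.

* **(K1)** $M$ has rational singularities, $\operatorname{Pic}M=\mathbb ZL_M$, and $\omega_M=L_M^{-4}$ [DN]. The theta group of $L_M$ for the action of $J[2]$ is a Heisenberg group, and $V$ is its irreducible representation of weight one [B1].
* **(K2)** If $C$ has a vanishing theta-null, then $M$ lies on a $J[2]$-stable quadric [B1]. Otherwise $S_k\to H^0(L_M^k)$ is bijective for $k\le2$ [B1], and is surjective with 16-dimensional kernel for $k=3$ [OP].
* **(K3)** A nonzero $\eta\in J[2]$ fixes two subspaces $\mathbb P^7$. Each meets $M$ in the Kummer threefold of the Prym variety $P_\eta$, embedded by second order theta functions. The general point of this threefold is stable. Moreover $P_\eta$ is the Jacobian of the Recillas curve $R$, which is non-hyperelliptic if $C$ has no vanishing theta-null [OP, §§2, 4; OR, §5].

## 1. The moduli space

Let $\pi:C\to\mathbb P^1$ be the triple cover. Let $p:X\to\mathbb P^1$ be its Galois closure, with group $\Gamma=S_3$ or $\mathbb Z/3$.

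If $\Gamma$ acts on a group $H$, a *Galois $H$-bundle* is an $H$-bundle $F$ on $X$ with a lift of the $\Gamma$-action such that $\gamma(fh)=\gamma(f)\gamma(h)$ and
$$\text{each stabilizer }\Gamma_x\text{ fixes a point of }F_x.\tag{$*$}$$
Condition $(*)$ is open and closed in families. It is the local type used in the dimension count of [OR, §4.3]. When $\Gamma$ acts trivially on $H$, Galois $H$-bundles are just $H$-bundles on $\mathbb P^1$.

Let $G=\mathrm{Spin}(8)$, with maximal torus $T$, centre $Z$, simple roots $\alpha_0,\dots,\alpha_3$ and highest root $\theta$. The group $\Gamma$ acts by pinned automorphisms permuting $\alpha_1,\alpha_2,\alpha_3$. A transposition fixes $\mathrm{Spin}(7)$, and a 3-cycle fixes $G^\Gamma=G_2$. We need two commuting pairs of subgroups:

* $A=\mathrm{SL}_2\subset G_2$, with roots $\pm\theta$, commutes with $B=\mathrm{SL}_2^3$, with roots $\pm\alpha_1,\pm\alpha_2,\pm\alpha_3$. In fact $Z_G(A)=B$.
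* $A'=\mathrm{SL}_3\subset G_2$, whose roots are the six $\Gamma$-fixed roots, commutes with $B'=\{\prod_{i=1}^3\alpha_i^\vee(t_i):t_1t_2t_3=1\}\subset B$.

Since $C=(X\times\{1,2,3\})/\Gamma$, Galois $B$-bundles are the same as $\mathrm{SL}_2$-bundles $E$ on $C$. Write $F_E$ for the induced Galois $G$-bundle. The group $A$ acts on $F_E$ by automorphisms.

Likewise $\eta\in J[2]$ gives a Galois bundle for the centre $\mu_2^3=Z\times\mu_2$ of $B$. The diagonal factor $\mu_2$ gives a bundle on $\mathbb P^1$, which is trivial. Twisting by the $Z$-factor defines an operation $F\mapsto\eta F$ with $\eta F_E=F_{E\otimes\eta}$.

Let $\mathcal N$ be the stack of Galois $G$-bundles. Semistability refers to the underlying $G$-bundle. An automorphism of a semistable bundle is determined by its value at one point, because endomorphisms of semistable vector bundles have constant rank.

Modifying a bundle over a non-branch point of $\mathbb P^1$ maps the affine Grassmannian $\mathrm{Gr}_G$ to $\mathcal N$. The *central charge* of a line bundle is its class in $\operatorname{Pic}\mathrm{Gr}_G=\mathbb Z$.

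**Lemma 1.** *The stack $\mathcal N$ is smooth and connected of dimension 14, and the central charge is injective on $\operatorname{Pic}\mathcal N$. The semistable locus has a good moduli space $N$, which is a normal projective variety with rational singularities. At a closed point $F$, the variety $N$ is étale locally*
$$H^1(X,\operatorname{ad}F)^\Gamma/\!/\operatorname{Aut}F.$$
*The point $F$ is closed if its underlying $G$-bundle is polystable.*

*Proof.* By $(*)$, the functor $F\mapsto(p_*F)^\Gamma$ identifies $\mathcal N$ with the stack of torsors under the parahoric group scheme $(p_*G_X)^\Gamma$. Its fibres are connected, with reductive quotients $G$, $\mathrm{Spin}(7)$ or $G_2$, so they have no characters. Smoothness, connectedness and the assertion on $\operatorname{Pic}$ follow from [H, Proposition 1, Theorems 2 and 3].

As a $G_2\times\Gamma$-module,
$$\mathfrak g=\mathfrak g_2\oplus\mathbb C^7\otimes(\mathbb C^3/\mathbb C).\tag{1}$$
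Hence $\dim\mathcal N=-14-7\chi(\pi_*\mathcal O_C/\mathcal O)=14$.

Choose a free orbit $O\subset X$. Let $W$ classify semistable $G$-bundles on $X$ trivialized over $O$. These objects have no automorphisms, and $W$ is affine over the semistable stack. So $W$ is affine over the projective moduli space $M_X(G)=W/\!/G^O$ (see [Al]).

The group $G^O\rtimes\Gamma$ acts on $W$, and $\mathcal N^{ss}=[W_0/G]$. Here $W_0\subset W^\Gamma$ is the component defined by $(*)$, and $G=(G^O)^\Gamma$. By Luna's finiteness theorem for fixed loci [Lu], the map $W^\Gamma/\!/G\to W/\!/(G^O\rtimes\Gamma)$ is finite. Thus $N=W_0/\!/G$ is projective. The assertions on singularities follow from Boutot's theorem and the slice theorem.

A polystable bundle has a closed $G^O$-orbit $\Omega$. At each point $x$ of the smooth variety $\Omega^\Gamma$, the tangent space is $(\mathfrak g^Ox)^\Gamma=\mathfrak gx$. So all $G$-orbits in $\Omega^\Gamma$ are open, and hence closed. ∎

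We obtain a $J[2]$-equivariant morphism $j:M\to N$, $E\mapsto F_E$.

## 2. Automorphisms and singularities

**Proposition 2.** *Let $F$ be a semistable Galois $G$-bundle. Then $\operatorname{Aut}F$ is connected. If it contains a semisimple element $a\neq1$, then $F\cong F_E$ for some semistable $E$.*

*Proof.* Write $a(f)=f\,u(f)$ with $u:F\to G$. Since $X$ is complete, $u$ takes values in a single semisimple conjugacy class $\mathcal C$. This class is $\Gamma$-stable.

In a simply connected group, the fundamental characters identify the set of semisimple classes with affine space. The fundamental characters of $G$ restrict to

* $1+\chi_7,\ \chi_8,\ \chi_8,\ \chi_{21}+\chi_7$ on $\mathrm{Spin}(7)$;
* $1+\chi_7$ (three times) and $\chi_{14}+2\chi_7$ on $G_2$.

Therefore $\mathcal C$ contains an element $s$ of the maximal torus $T_0=T^\Gamma$ of $G_2$, and $\mathcal C\cap G^{\Gamma_x}$ is a single $G^{\Gamma_x}$-class for each $x$.

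The set $u^{-1}(s)$ is a $\Gamma$-stable reduction of $F$ to $H=Z_G(s)$. It satisfies $(*)$: if $f$ is $\Gamma_x$-fixed, then $u(fg)=s$ for some $g\in G^{\Gamma_x}$.

By Steinberg's theorem $H$ is connected, so it is generated by $T$ and the root groups with $\alpha(s)=1$. On $T_0$, the six $\Gamma$-fixed roots restrict to the long roots of $G_2$, and the others restrict to short roots. There are two cases.

* No short root is trivial on $s$. Then $H\subset A'B'$ and $s\in A'$.
* Some short root is trivial on $s$. After conjugating in $G_2$, we have $s\in\ker(\alpha_1|_{T_0})=\theta^\vee(\mathbb G_m)$. Every root other than $\pm\theta,\pm\alpha_1,\pm\alpha_2,\pm\alpha_3$ pairs to $\pm1$ with $\theta^\vee$. Since $s\ne1$, we get $H\subset AB$ and $s\in A$.

Denote the relevant pair by $(A^*,B^*)$, and extend $u^{-1}(s)$ to a Galois $A^*B^*$-bundle $F^*$. The group $A^*B^*/B^*$ is semisimple with trivial $\Gamma$-action, so $F^*/B^*$ descends to $\mathbb P^1$. Its adjoint bundle pulls back to a direct summand of $\operatorname{ad}F$, and is therefore semistable. By Grothendieck's classification, the descended bundle is trivial.

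A section gives a Galois $B^*$-reduction of $F^*$. We can choose it to pass through a given point $f_0\in u^{-1}(s)$. Since $B^*\subset B$, we have $F\cong F_E$. The bundle $E$ is semistable because the pullback of $\operatorname{ad}E$ is a summand of $\operatorname{ad}F$.

The reduction also gives an action of $A^*$ on $F$. In this action $s$ agrees with $a$ at $f_0$, hence everywhere. So every semisimple element of $\operatorname{Aut}F$ lies in the identity component. So does every unipotent element, and $\operatorname{Aut}F$ is connected. ∎

Closed points have reductive stabilizers. Thus closed points outside $j(M)$ have trivial stabilizer. It follows that $N^\circ=N\setminus j(M)$ is smooth and is an open substack of $\mathcal N$.

**Proposition 3.** *For polystable $E$, the variety $N$ is étale locally at $j(E)$ the following hypersurface in $\mathbb C^{15}$.*

| | $E$ | $\operatorname{Aut}F_E$ | Equation |
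|---|---|---|---|
| (a) | stable | $\mathrm{SL}_2$ | $p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}$ |
| (b) | $\xi\oplus\xi^{-1}$, $\xi^2\ne\mathcal O$ | $\mathrm{SL}_3$ | $uv-\det z$ |
| (c) | $\eta\oplus\eta$, $\eta^2=\mathcal O$ | $G_2$ | $w^2-\det q+y^tqy$ |

*Here $z$ is a $3\times3$ matrix, $q$ is a symmetric $4\times4$ matrix, and $y\in\mathbb C^4$. The scheme $\operatorname{Sing}N$ is normal of dimension 9, with support $j(M)$.*

*Proof.* The bundle $F_E$ is unitary flat, so it is a closed point by Lemma 1. Its automorphism group is connected and reductive. Put $H^i=H^i(X,\operatorname{ad}F_E)^\Gamma$.

(a) As an $A$-module, $\mathfrak g$ is the sum of $\mathfrak a$, the trivial module $\mathfrak b$, and copies of $\mathbb C^2$. The summand $\mathfrak b$ contributes $H^i(C,\operatorname{ad}E)$. Hence $H^0$ is $\mathfrak a$ plus copies of $\mathbb C^2$. It is reductive, and a Cartan subalgebra of $\mathfrak a$ is its own centralizer in it. So $H^0$ has rank one and equals $\mathfrak a$.

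Then $\dim H^1=17$, and $H^1=\mathbb C^9\oplus(\mathbb C^2)^4$. The quotient is given by the Plücker relation.

(b) The norm of $\xi$ on $\mathbb P^1$ is trivial, so $F_E$ reduces to $B'$, and $A'$ acts on it. We have
$$\mathfrak g=\mathfrak a'\oplus\mathfrak b'\oplus(\mathbb C^3\otimes P)\oplus(\mathbb C^3\otimes P)^*,$$
where $P$ is spanned by the root vectors of $\alpha_1,\alpha_2,\alpha_3$. The modules $\mathfrak b'$, $P$, $P^*$ contribute the cohomology of $\pi_*\mathcal O_C/\mathcal O$, $\xi^2$, $\xi^{-2}$ respectively.

Thus $H^0=\mathfrak a'$ and $H^1=\mathbb C^4\oplus(\mathbb C^3)^3\oplus(\mathbb C^{3*})^3$. The invariants of the last two summands are the nine pairings $z_{ij}$ and the two determinants $u,v$.

(c) Using $J[2]$, we may take $E$ trivial. Then $\operatorname{Aut}F_E=G_2$, and $H^1=(\mathbb C^7)^4$ by (1). Let $\phi$ be the invariant 3-form. By [Sc], the invariants are generated by
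$$q_{ij}=\langle v_i,v_j\rangle,\qquad y_i=(-1)^i\phi(v_1,\dots,\widehat{v_i},\dots,v_4),\qquad w=(*\phi)(v_1,\dots,v_4).$$
The coassociator identity [HL, IV.1] says that $w^2+\langle\sum y_iv_i,\sum y_iv_i\rangle=\det q$. This relation is irreducible and the quotient has dimension 14, so it is the only relation.

The three Jacobian ideals are
$$(p_{ij}),\qquad(u,\ v,\ 2\times2\text{ minors of }z),\qquad(w,\ qy,\ \operatorname{adj}q-yy^t).$$
The first defines $\mathbb C^9$. The second defines $\mathbb C^4$ times the cone over $\mathbb P^2\times\mathbb P^2$. The third contains $\det q$, and defines $(\mathbb C^3)^4/\!/\mathrm{SO}_3$ by Weyl's second fundamental theorem. All three are normal of dimension 9. ∎

## 3. A map to $E_8$-bundles on the line

Let $\mathcal E$ be the smooth stack of $E_8$-bundles on $\mathbb P^1$. Its points are the dominant coweights $\lambda$. Specialization is given by the dominance order, and the codimension of a point is $h^1(\operatorname{ad})$ [Ra].

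The nontrivial bundles form an irreducible divisor $\Delta$, the closure of the highest coroot. The bundles with $|\lambda|^2\ge4$ form the closure $\Sigma$ of the single point given by
$$\lambda_0=(1,1,1,1,0,0,0,0).$$
Exactly 14 roots take the value 2 on $\lambda_0$, exactly 64 take the value 1, and none takes a larger value. So $\Sigma$ has codimension 14.

**Lemma 4.** *$\mathcal O(\Delta)$ has central charge 1, and $\Delta$ has multiplicity at least 2 along $\Sigma$.*

*Proof.* The central charge identifies $\operatorname{Pic}\mathcal E$ with $\mathbb Z$ [So]. The class of $\Delta$ generates, since the complement of $\Delta$ is $BE_8$. The determinant bundle of $\operatorname{ad}(-1)$ has central charge 60, twice the dual Coxeter number [KNR]. Its canonical section therefore has divisor $60\Delta$. At $\lambda_0$ this section vanishes to order at least $h^0(\operatorname{ad}(-1))=64+28>60$. ∎

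Let $U\subset\mathbb P^1$ be the complement of the branch points. Write $\Pi=\pi_1(U)=\langle\gamma_i\mid\prod\gamma_i=1\rangle$, and let $\mu:\Pi\to\Gamma$ be the monodromy.

Fix a Recillas curve $r:R\to\mathbb P^1$ [OR, §5]. It has genus 3 and degree 4. Its monodromy lifts $\mu$ through $S_4\to S_3$ and sends each $\gamma_i$ to a transposition or a 3-cycle. Fix a theta characteristic $\kappa$ on $R$ with $h^0(\kappa)=0$.

**Proposition 5.** *There is a morphism $\Phi:\mathcal N\times\mathcal N\to\mathcal E$ with the following properties.*

1. *$\Phi^*\mathcal O(\Delta)$ has central charge 1 in each variable.*
2. *$\Phi(\eta F,\eta F')\cong\Phi(F,F')$ for all $\eta\in J[2]$.*
3. *Given polystable $\mathrm{SL}_2$-bundles $E,E'$ on $R$, there are semistable $F,F'$ such that $\Phi(F,F')$ is induced by a $\mathrm{Spin}(16)$-bundle with vector bundle $r_*(E\otimes E'\otimes\kappa)(1)$. If $E,E'$ are stable, then $F,F'\in N^\circ$.*

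*Proof.* **Step 1: subgroups.** Write $\mathbb C^{16}=(\mathbb C^2\otimes\mathbb C^2)\otimes\mathbb C^4$, a sum of four copies of $\mathbb C^2\otimes\mathbb C^2$. Let $K=\mathrm{SL}_2^4$ act on their first factors and $K'=\mathrm{SL}_2^4$ on their second factors. Let $\mathrm{SO}_4$ act on $\mathbb C^4$. These actions lift to $\mathrm{Spin}(16)$, the last because it has even multiplicity.

Let $\pm\ell_i$ and $\pm\ell_i'$ be the roots of $K$ and $K'$. Choose $\mathrm{Spin}(16)\to E_8$ so that all $\frac12\sum\pm\ell_i$ and $\frac12\sum\pm\ell_i'$ are roots. We obtain two orthogonal subsystems $D_4$, and hence commuting subgroups $G\supset K$ and $G'\supset K'$ isomorphic to $\mathrm{Spin}(8)$. Each $D_4$ lattice is primitive and their sum has index 4, so $G$ and $G'$ have the same centre $Z$. Identify $G'$ with $G$ by an isomorphism that is the identity on $Z$.

A signed permutation matrix in $\mathrm{SO}_4$ normalizes $G$ and $G'$. On
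$$\mathfrak g=\mathfrak{sl}_2^4\oplus(\mathbb C^2)^{\otimes4}\tag{2}$$
it permutes the factors, up to a scalar on the second summand. This scalar is 1. Indeed, the root line of $\frac12\sum\ell_i$ is the whole weight 4 space in $\mathfrak e_8$ for the diagonal $\mathrm{SL}_2\subset K$. It is therefore preserved by $\mathrm{SO}_4$, which has no nontrivial characters.

So a transposition fixes a subalgebra of $\mathfrak g$ of dimension $9+12=21$, and a 3-cycle fixes one of dimension $6+8=14$. By the classification of automorphisms of finite order [K, Ch. 8], both are outer and are $G$-conjugate to pinned automorphisms. The same holds for $G'$.

**Step 2: a finite local system.** The square of $\kappa\otimes r^*\mathcal O(1)$ is the line bundle of the ramification divisor of $r$. This defines a $\pm1$-local system $\varepsilon$ on $r^{-1}(U)$, with monodromy $(-1)^{e-1}$ at a point of ramification index $e$.

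Let $\omega:\Pi\to\mathrm{SO}_4$ be the monodromy of $r_*\varepsilon$. Its values are signed permutation matrices. Each $\omega(\gamma_i)$ is a plane rotation through $2\pi/n_i$, with $n_i=4$ at a simple branch point and $n_i=3$ otherwise. In $E_8$,
$$\omega(\gamma_i)\text{ is conjugate to }\exp(2\pi\sqrt{-1}\,\lambda_0/n_i).\tag{3}$$
By Step 1, we may number the nodes so that the induced map $\Pi\to\operatorname{Out}G$ is $\mu$. The same then holds for $G'$, since $\operatorname{Out}G=\operatorname{Aut}Z$.

Call a lift $\Pi\to G\rtimes\Gamma$ of $\mu$ *admissible* if it sends each $\gamma_i$ to a $G$-conjugate of $\mu(\gamma_i)$. Such a lift defines a flat Galois bundle.

There is an admissible lift $c(\gamma)\mu(\gamma)$ inducing $\operatorname{Ad}\omega(\gamma)$ on $G$. To see this, choose lifts of the $\gamma_i$ by Step 1. Their product lies in $Z$. Conjugating the $i$-th lift by $z_i\in Z$ changes the product by
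$$\sum_i\mu(\gamma_1\cdots\gamma_{i-1})(1-\mu(\gamma_i))z_i.$$
These elements exhaust $Z$, because $Z$ has no nonzero $\Gamma$-coinvariants. So the product can be made trivial.

Choose $c'$ for $G'$ in the same way, and write
$$\omega(\gamma)=c(\gamma)c'(\gamma)\rho(\gamma).$$
Then $\rho(\gamma)$ acts on both $G$ and $G'$ by $\mu(\gamma)$. The cocycle identities for $c,c'$ show that $\rho:\Pi\to E_8$ is a homomorphism. Its image is finite, since the centralizer of $GG'$ is $Z$. By admissibility, $\rho(\gamma_i)$ is conjugate to $\omega(\gamma_i)$.

**Step 3: the morphism.** Let $Y\to X\to\mathbb P^1$ be the Galois cover with group $\rho(\Pi)$. Pull $F$ and $F'$ back to $Y$, and form the equivariant $E_8$-bundle
$$(F\times_YF')\times^{G\times G'}E_8,\qquad\gamma[f,f',h]=[\gamma f,\gamma f',\gamma h].$$
By $(*)$, its local types are given by (3).

Every root satisfies $|\alpha(\lambda_0/n_i)|<1$. Under this condition, equivariant bundles of the given local type correspond, in families, to parabolic bundles on $\mathbb P^1$ [TW, §2]. Explicitly, one reglues an equivariant local trivialization by $t^{\lambda_0/n_i}$, where $t$ is a coordinate at the branch point. Forgetting the parabolic structure defines $\Phi$.

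Property 1 holds because $G$ and $G'$ have Dynkin index 1 in $E_8$. Property 2 holds because the diagonal $Z\subset G\times G'$ maps trivially to $E_8$.

**Step 4: property 3.** Regard $E$ and $E'$ as $\mathrm{SU}(2)$-local systems. The monodromy of $r_*(E\otimes E'\otimes\varepsilon)$ is $aa'\omega$, for cocycles $a,a'$ with values in $K,K'$. The lifts $ac\mu$ and $a'c'\mu$ are admissible, since $E$ and $E'$ have no local monodromy. Let $F,F'$ be the resulting Galois bundles. Their adjoint bundles are unitary, so they are semistable.

By construction, $\Phi(F,F')$ is the extension of the local system $aa'\omega$ with the logarithms in (3). These logarithms lie in $\mathfrak{so}_{16}$. On $\mathbb C^{16}$ they have exponents $0,\pm\frac14$ or $0,\pm\frac13$. The direct image of $\kappa\otimes r^*\mathcal O(1)$ has exponents $(k-\frac{e-1}2)/e$, for $0\le k<e$, which are the same. So the associated vector bundle is $r_*(E\otimes E'\otimes\kappa)(1)$.

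Finally, $\operatorname{Lie}\operatorname{Aut}F=\mathfrak g^\Pi$. If $E$ is stable, the first summand of (2) has no invariants. Brackets of elements of the second summand lie in the first, so $\mathfrak g^\Pi$ is abelian. The point $F$ is closed by Lemma 1. Proposition 3 then gives $F\in N^\circ$. The same applies to $F'$. ∎

## 4. The Picard group and the singular scheme

**Proposition 6.** *The class group of $N$ is generated by an ample line bundle $L$, with $j^*L=L_M$ and $\omega_N=L^{-12}$. The singularities of $N$ are Gorenstein and canonical. The morphism $j$ is an isomorphism onto the scheme $\operatorname{Sing}N$.*

*Proof.* Proposition 5 gives a line bundle $L$ on $\mathcal N$ of central charge 1. It generates $\operatorname{Pic}\mathcal N$ by Lemma 1. Stabilizers of closed points have no nontrivial characters, by §2, so $L$ descends to $N$ by Kempf's lemma.

Every divisor on $N^\circ$ extends to the smooth stack $\mathcal N$, and $N\setminus N^\circ$ has codimension 5. Hence $L$ generates $\operatorname{Cl}N$.

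Modifying $E$ at a general point of $C$ modifies $F_E$ through a root subgroup $\mathrm{SL}_2$, which has Dynkin index 1. So $j^*L$ has central charge 1 and equals $L_M$. It follows that $L$ is the ample generator and that $j$ is finite.

The canonical bundle of $\mathcal N$ is the determinant of cohomology of the adjoint bundle on $\mathbb P^1$. Its central charge is $-2h^\vee(D_4)=-12$ [KNR]. Thus $\omega_N=L^{-12}$. Since $N$ has rational singularities, it is Gorenstein and canonical.

For stable $E$, we can recover $E$ from $F_E$. Indeed $\operatorname{Aut}F_E=A$, and every automorphism of $A$ is inner. So an isomorphism $F_E\cong F_{E'}$, with $E,E'$ stable, can be made $A$-equivariant. It then preserves the reduction
$$\{f:a(f)=fa\text{ for all }a\in A\}$$
to $Z_G(A)=B$, and $E\cong E'$.

Therefore $j:M\to\operatorname{Sing}N$ is finite and birational. Its target is normal by Proposition 3, so it is an isomorphism. ∎

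From now on we identify $M$ with $\operatorname{Sing}N$. Restriction identifies the theta group of $L$ with that of $L_M$. By (K1), this has two consequences.

* $h^0(N,L)$ is divisible by 16.
* The stabilizer in $J[2]$ of any $x\in N$ has order at most 16. Indeed its preimage in the theta group acts on the line $L_x$, so it is isotropic for the commutator pairing.

## 5. Proof of Theorem A

Put $d=L^{14}$.

**Step 1: $|L|$ has no base points.** Ambro's theorem [Am] applies to a klt variety of dimension $n\ge3$ with $-K=(n-2)L$, where $L$ is ample and Cartier. It says that $|L|$ is nonempty and that its general member is normal and klt. Hence there is a chain
$$N=N_{14}\supset N_{13}\supset\dots\supset N_2$$
of such divisors.

For $i\ge3$ the variety $N_i$ is Fano, so $H^1(N_i,\mathcal O)=0$ and sections of $L$ restrict surjectively. The surface $N_2$ is a K3 surface with Du Val singularities. Therefore
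$$h^0(N,L)=12+h^0(N_2,L)=14+d/2,\tag{4}$$
and $|L|$ has the same base locus on $N$ as on $N_2$.

On a smooth K3 surface, the base locus of a nef and big line bundle is empty or is a single smooth rational curve [SD]. So our base locus is empty, a point, or an irreducible rational curve. It is stable under $J[2]=(\mathbb Z/2)^8$. An elementary abelian 2-subgroup of $\mathrm{PGL}_2$ has order at most 4. A nonempty base locus would therefore contain a point whose stabilizer has order at least 64, which is impossible.

**Step 2: $d=4$.** By Step 1 and Bertini's theorem, a general $N_3$ misses $M$ and is smooth. Its anticanonical bundle is $L$. For a normal projective variety of dimension at least 4, restriction to a general member of an ample base-point-free system is an isomorphism on class groups [RS]. Thus $\operatorname{Pic}N_3=\mathbb ZL$.

A smooth Fano threefold whose Picard group is generated by $-K$ has $(-K)^3\le22$ [IP]. So the number (4) is at most 25. Since it is divisible by 16, we get $h^0(N,L)=16$ and $d=4$.

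**Step 3: two possibilities.** The restriction $H^0(N,L)\to V$ is nonzero by Step 1, and both sides are irreducible. So it is an isomorphism. Hence $|L|$ defines a finite morphism $\varphi:N\to\mathbb P^{15}$ extending the theta map. Either $\varphi$ is birational onto a quartic $Q$, or it has degree 2 onto a quadric.

In the first case $\omega_N\cong\varphi^*\omega_Q$. So the conductor is trivial and $N\cong Q$. Then $\operatorname{Sing}Q=M$ as schemes.

In the second case the quadric is smooth, since its vertex is a proper Heisenberg-invariant subspace. As $N$ is Cohen–Macaulay, $\varphi$ is a flat double cover. The formula $\omega_N=L^{-12}$ shows that the branch divisor is a quartic section. The local equation $w^2=f$ identifies $\operatorname{Sing}N=M$ with the singular scheme of that divisor.

**Step 4: in the first case $Q$ is invariant.** The equation of $Q$ is an eigenvector for the theta group. Lift a nonzero $\eta\in J[2]$ to an involution $\iota$, so that $\iota^*Q=\pm Q$.

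Take a stable point of $M$ fixed by $\eta$. By (K3), the normal space to $M$ in $\mathbb P^{15}$ there has eigenspaces of dimensions $7-3=4$ and $2$. By Proposition 3(a), the Hessian of $Q$ is nondegenerate on this normal space. A nondegenerate anti-invariant form would force the two dimensions to be equal. So $\iota^*Q=Q$.

**Step 5: which case occurs.** If $C$ has no vanishing theta-null, then $M$ lies on no quadric. So the first case occurs, and $Q=Q_C$ by Step 4.

Now let $C$ have a vanishing theta-null, and let $\xi$ be the equation of the quadric in (K2). It is nondegenerate, as in Step 3. If $\iota,\iota'$ are anticommuting involutions in the theta group, then one of the involutions $\iota,\ \iota',\ \sqrt{-1}\,\iota\iota'$ fixes $\xi$. On an eigenspace $\mathbb P^7$ of that involution, $\xi$ is nonzero.

Suppose that the first case occurred. The Kummer variety of an indecomposable principally polarized abelian threefold lies in the singular locus of a unique quartic [B2]. So $Q|_{\mathbb P^7}$ would be a multiple of $\xi^2|_{\mathbb P^7}$. The derivatives of $Q$ normal to $\mathbb P^7$ vanish along it, by invariance. Thus $\operatorname{Sing}Q\cap\mathbb P^7=M\cap\mathbb P^7$ would have dimension at least 6, contradicting (K3). ∎

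## 6. Proof of Theorem B

Identify $N$ with $Q=Q_C$. The line bundle $\Phi^*\mathcal O(\Delta)$ descends to $N\times N$, as in Proposition 6. Since $H^1(N,\mathcal O)=0$, Proposition 5(1) identifies it with $L\boxtimes L$. The equation of $\Delta$ therefore pulls back to a bilinear form $b\in V\otimes V$.

In Proposition 5(3), write
$$r_*(E\otimes E'\otimes\kappa)(1)=\bigoplus_{i=1}^8\bigl(\mathcal O(d_i)\oplus\mathcal O(-d_i)\bigr).$$
Then $h^0(E\otimes E'\otimes\kappa)=\sum|d_i|$. The coweight $\lambda$ of $\Phi(F,F')$ satisfies $|\lambda|^2=\sum d_i^2$.

First take $E$ and $E'$ trivial. Since $h^0(\kappa)=0$, we get $\lambda=0$, so $b\ne0$. By Proposition 5(2), $b$ is an eigenvector for the diagonal action of the theta group. Since $V$ is irreducible, $b$ is nondegenerate.

Next, $R$ is non-hyperelliptic of genus 3. Pauly proved that for a general $E\in\mathcal{SU}_R(2)$ there is a stable $E''$ of determinant $\omega_R$ with $h^0(E\otimes E'')=4$ [P]. Taking $E'=E''\otimes\kappa^{-1}$ gives $|\lambda|^2\ge4$. So
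$$\Xi=\Phi^{-1}(\Sigma)\cap(N^\circ\times N^\circ)$$
is nonempty. Since $\mathcal E$ is smooth and $\Sigma$ has codimension 14, we have $\dim\Xi\ge28-14=14$.

Let $(x,y)\in\Xi$. By Lemma 4, the restriction of $b$ to $Q\times Q$ vanishes to order at least 2 at $(x,y)$. Hence $b(\cdot,y)$ is the tangent hyperplane to $Q$ at $x$, and $b(x,\cdot)$ is the tangent hyperplane at $y$.

As $b$ is nondegenerate, each of $x$ and $y$ determines the other. Both projections $\Xi\to Q$ are therefore injective, and so dominant. Thus the linear isomorphism $y\mapsto b(\cdot,y)$ carries $Q$ onto its dual variety.

The theta group eigenvectors in $V\otimes V$ are the forms attached to the theta characteristics of $C$. Each of these carries $M$ onto $\mathcal{SU}_C(2,\omega_C)$ [OP, §1]. This gives the last assertion. ∎

## 7. Proof of Theorem C

Let $I'\subset I$ be the ideal generated by the partial derivatives of $Q=Q_C$. By Theorem A, its saturation is $I$.

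**Lemma 7.** *If $q_i\in S_2$ and $\sum q_i\,\partial_iQ=0$, then all $q_i$ vanish.*

*Proof.* We first show that $H^0(M^s,T_M\otimes L)=0$, where $M^s$ is the stable locus. Let $\mathcal B$ be the stack of $\mathrm{SL}_2$-bundles on $C$, with universal bundle $\mathcal U$.

By the Hecke correspondence, $\mathbb P(\mathcal U)$ is also a $\mathbb P^1$-bundle over the stack of pairs $(x,E')$ with $\det E'=\mathcal O(-x)$. On these fibres $L$ has degree 1, and the tautological quotient $\mathcal O(1)$ has degree $-1$. So $L\otimes\mathcal O(2)$ has no cohomology. Pushing forward gives
$$H^1(C\times\mathcal B,L\otimes\operatorname{ad}\mathcal U)=0.$$
The non-stable locus in $\mathcal B$ has codimension 3, so removing it does not change $H^1$. Over the stable locus this group is $H^0(M^s,T_M\otimes L)$.

The derivation $D=\sum q_i\partial_i$ kills $Q$, so it preserves $I'$ and $I$. It thus defines a section of $T_M\otimes L$, which must vanish. Hence $q_i=\ell x_i$ on $M$ for some $\ell\in V$. Since $I_2=0$, these equalities hold in $S$. Then $0=DQ=4\ell Q$, so $\ell=0$. ∎

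**The resolution.** Let $\mathcal R=\bigoplus_kH^0(M,L^k)$. By (K1) and Kodaira vanishing, $\mathcal R$ is Gorenstein of dimension 10, with canonical module $\mathcal R(-4)$. Its Betti numbers over $S$ therefore satisfy $\beta_{i,k}=\beta_{6-i,12-k}$.

By (K2), its first graded pieces have dimensions $1,16,136,800$. Symmetry gives the $h$-vector $(1,6,21,40,21,6,1)$. Multiplying by $(1-t)^6$, we find
$$\sum(-1)^i\beta_{i,k}t^k=1-16t^3-9t^4+144t^5-240t^6+144t^7-9t^8-16t^9+t^{12}.\tag{5}$$

The rings $\mathcal R$ and $S/I$ agree in degrees at most 3. By the Koszul complex, they have the same $\beta_{i,k}$ for $k-i\le2$. There are no quadrics in $I$, and Lemma 7 excludes linear syzygies among the cubics. So in this range only $\beta_{0,0}=1$ and $\beta_{1,3}=16$ are nonzero.

Duality determines the range $k-i\ge4$, and (5) then determines $k-i=3$. In particular $\beta_{0,k}=0$ for $k>0$. So $\mathcal R=S/I$, and the resolution is as stated.

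The resolution gives $\dim I_4/I'_4=9$ and
$$\dim I_5=16\cdot136+9\cdot16-144=16\cdot136.$$
By Lemma 7 this equals $\dim I'_5$. Since $I$ is generated in degrees at most 4, we get $I_d=I'_d$ for all $d\ge5$.

**The nine quartics.** Let $C_t$ be a local universal deformation of $C$, with a theta structure. This identifies all the spaces $V_t$ equivariantly with $V$, and we may choose equations $Q_t$ depending holomorphically on $t$.

Let $\dot Q$ be the derivative in a nonzero tangent direction. It is Heisenberg-invariant. Differentiating $Q_t(x_t)=0$ along a family of stable points $x_t\in M_t$, and using $dQ|_M=0$, shows that $\dot Q\in I_4$. It remains to prove that $\dot Q\notin I'_4$.

We have $I'_4\cong V\otimes V^*$, so by Schur's lemma its only invariant elements are the multiples of $Q$. If $\dot Q\in I'_4$, we may therefore rescale $Q_t$ so that $\dot Q=0$.

Let $o_t$ be the point given by the trivial bundle, and let $f_t$ be an affine equation of $Q_t$. Consider the ideal generated by $f_t$, its first derivatives, and the $2\times2$ minors of its Hessian. This ideal does not depend on local coordinates or on the choice of equation. In the model of Proposition 3(c) it is $(w,q_{ij},y_i)$, the maximal ideal of $o_t$.

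Differentiate the vanishing of these generators at $o_t$. Since $\dot f=0$, we get $\dot o=0$. But the coordinates of $o_t$ are the second order theta constants of $C_t$. The theta constant map is an immersion at indecomposable period matrices [Sa], and the period map is an immersion at non-hyperelliptic curves. This is a contradiction. ∎

## References

[Ab] T. Abe, *Projective normality of the moduli space of rank 2 vector bundles on a generic curve*, Trans. AMS 362 (2010).

[Al] J. Alper, *Good moduli spaces for Artin stacks*, Ann. Inst. Fourier 63 (2013).

[Am] F. Ambro, *Ladders on Fano varieties*, arXiv:alg-geom/9710005.

[B1] A. Beauville, *Fibrés de rang 2 sur une courbe, fibré déterminant et fonctions thêta*, I and II, Bull. SMF 116 (1988) and 119 (1991).

[B2] A. Beauville, *The Coble hypersurfaces*, C. R. Math. 337 (2003).

[BP] A. Boysal, C. Pauly, *Strange duality for Verlinde spaces of exceptional groups at level one*, IMRN (2010).

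[BV] S. Brivio, A. Verra, *The theta divisor of $\mathcal{SU}_C(2,2d)^s$ is very ample if $C$ is not hyperelliptic*, Duke Math. J. 82 (1996).

[DN] J.-M. Drezet, M. S. Narasimhan, *Groupe de Picard des variétés de modules de fibrés semi-stables sur les courbes algébriques*, Invent. Math. 97 (1989).

[vGI] B. van Geemen, E. Izadi, *The tangent space to the moduli space of vector bundles on a curve and the singular locus of the theta divisor of the Jacobian*, arXiv:math/9805037.

[GSW] L. Gruson, S. Sam, J. Weyman, *Moduli of Abelian varieties, Vinberg θ-groups, and free resolutions*, arXiv:1203.2575.

[H] J. Heinloth, *Uniformization of $\mathcal G$-bundles*, Math. Ann. 347 (2010).

[HL] R. Harvey, H. B. Lawson, *Calibrated geometries*, Acta Math. 148 (1982).

[IP] V. Iskovskikh, Yu. Prokhorov, *Fano varieties*, Encyclopaedia Math. Sci. 47 (1999).

[K] V. Kac, *Infinite dimensional Lie algebras*, 3rd ed. (1990).

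[KNR] S. Kumar, M. S. Narasimhan, A. Ramanathan, *Infinite Grassmannians and moduli spaces of $G$-bundles*, Math. Ann. 300 (1994).

[La] Y. Laszlo, *Local structure of the moduli space of vector bundles over curves*, Comment. Math. Helv. 71 (1996).

[Lu] D. Luna, *Adhérences d'orbite et invariants*, Invent. Math. 29 (1975).

[Ma] C. Manon, *Bounds on generators and relations for the algebra of $SL_2(\mathbb C)$ conformal blocks*, arXiv:1211.1580.

[NR] M. S. Narasimhan, S. Ramanan, *Moduli of vector bundles on a compact Riemann surface*, Ann. of Math. 89 (1969); *2θ-linear systems on abelian varieties*, in Vector bundles on algebraic varieties (Bombay, 1984).

[OP] W. Oxbury, C. Pauly, *Heisenberg invariant quartics and $\mathcal{SU}_C(2)$ for a curve of genus four*, arXiv:alg-geom/9703026.

[OR] W. Oxbury, S. Ramanan, *Trigonal curves and Galois Spin(8)-bundles*, arXiv:math/9907114.

[P] C. Pauly, *Self-duality of Coble's quartic hypersurface and applications*, Michigan Math. J. 50 (2002).

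[Ra] A. Ramanathan, *Deformations of principal bundles on the projective line*, Invent. Math. 71 (1983).

[RS] G. V. Ravindra, V. Srinivas, *The Grothendieck–Lefschetz theorem for normal projective varieties*, arXiv:math/0511134.

[Sa] R. Sasaki, *Modular forms vanishing at the reducible points of the Siegel upper-half space*, J. reine angew. Math. 345 (1983).

[Sc] G. Schwarz, *Invariant theory of $G_2$ and $\mathrm{Spin}_7$*, Comment. Math. Helv. 63 (1988).

[SD] B. Saint-Donat, *Projective models of K3 surfaces*, Amer. J. Math. 96 (1974).

[So] C. Sorger, *On moduli of $G$-bundles on a curve for exceptional $G$*, Ann. Sci. ÉNS 32 (1999).

[TW] C. Teleman, C. Woodward, *Parabolic bundles, products of conjugacy classes and Gromov–Witten invariants*, Ann. Inst. Fourier 53 (2003).
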